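\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Unstable helical waves in swirling jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid stability of vortex columns that carry an axial flow. The Batchelor trailing vortex is shown to be linearly, and hence nonlinearly, unstable at every swirl number $q>0$. Instability had been proved for $q<1.251$ and was expected to cease at $q\approx2.31$. The growing modes are long helical waves which bifurcate from a singular neutral mode at the axis. The direction of bifurcation is fixed by an index that depends on the swirl profile and the azimuthal wave number, but not on the axial flow. For Gaussian vorticity this index changes sign infinitely often. For an open and dense set of monotone vorticity profiles, an arbitrarily weak axial flow with a nondegenerate extremum on the axis is destabilizing. The growth rates are small, and we find them to leading order.
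\end{abstract}

\maketitle

\section{Introduction}

A vortex column is a steady motion of an ideal fluid in which each particle travels on a helix about a fixed axis. In cylindrical coordinates $(r,\varphi,z)$ its velocity is $\bar{\mathbf v}=r\Omega\,\mathbf e_\varphi+U\mathbf e_z$, and it solves the Euler equations
\begin{equation}\label{euler}
\partial_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla P=0,\qquad \nabla\cdot\mathbf v=0
\end{equation}
whatever the angular velocity $\Omega$ and the axial velocity $U$ are, as functions of $r$. The column is linearly unstable if the linearization of \eqref{euler} has a solution proportional to $e^{i(n\varphi+kz-nct)}$, of finite energy per unit length, with $n\im c>0$.

Such flows model swirling jets and the wakes of aircraft, and their instabilities are much studied in connection with vortex breakdown. The standard example is the trailing vortex of Batchelor \cite{Ba},
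\begin{equation}\label{batchelor}
\Omega=q\,\frac{1-e^{-r^2}}{r^2},\qquad U=e^{-r^2},
\end{equation}
where $q>0$ is the swirl number. For large $q$ it is a Lamb--Oseen vortex carrying a comparatively weak jet. A basic question is whether strong enough swirl suppresses the instability of the jet, that is, whether there is a critical value of $q$ above which \eqref{batchelor} has no growing mode.

In the absence of axial flow, Gallay and Smets \cite{GS} proved spectral stability under three-dimensional perturbations for a class of vortices with decreasing vorticity. Their class contains the Lamb--Oseen and Kaufmann--Scully vortices. They leave axial flows aside, and the classical sufficient condition for stability of Howard and Gupta \cite{HG} does not cover all wave numbers for \eqref{batchelor} at any $q$.

Most of what is known with axial flow is numerical or formal. The computations of Lessen, Singh and Paillet \cite{LSP} indicated that \eqref{batchelor} becomes stable near $q=1.5$. Leibovich and Stewartson \cite{LS} derived a sufficient condition for instability to short waves, which holds for \eqref{batchelor} when $q<\sqrt2$. Stewartson and Brown \cite{SB} then found weakly growing ``centre modes'' up to $q\approx2.31$, and Heaton \cite{He} placed these in an infinite family. This last value is commonly quoted as the end of the inviscid instability, while the instabilities known at larger swirl are viscous \cite{FJ}.

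The best rigorous result is due to Albritton and O\.za\'nski \cite{AO}. They construct the short waves of \cite{LS}, obtaining the instability of \eqref{batchelor} for $q<\log2/\sqrt{1-\log2}\approx1.251$, and they show that linear instability of a column implies nonlinear instability. They also ask how growing modes of vortex columns are related to the theory of neutral limiting modes for shear flows.

\medskip
\textbf{The main results.} We prove that there is no critical swirl number. The Batchelor vortex is linearly unstable for every $q>0$ (Theorem \ref{T:batchelor}), and consequently it is nonlinearly unstable (Corollary \ref{C:nonlinear}).

Our first step is a general criterion. To a vortex with decreasing vorticity and an azimuthal wave number $n\ge2$ we attach a real number $I_n$, computed from the planar Rayleigh equation. If $I_n<0$, then any axial flow with a nondegenerate extremum on the axis makes the column unstable to long waves, with a growth rate of order $|k|^{1+\sqrt{n^2+8}}$ (Theorem \ref{T:criterion}). The profiles are assumed to be smooth, localized, and analytic near the axis. The strength of the axial flow plays no role in the criterion.

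Our second step is to find the sign of $I_n$. For the Lamb--Oseen vortex it is negative on a set of $n$ of positive lower density. For the Kaufmann--Scully vortex it is negative for all $n\ge2$ (Remark \ref{R:KS}). Thus the stability of these two vortices, proved in \cite{GS}, is lost under arbitrarily weak axial flow. Finally, the profiles with some $I_n<0$ are open and dense (Theorem \ref{T:generic}).

The modes found here grow very slowly, so our results are compatible with computations that see no appreciable growth at large swirl. The proof does not locate the smallest unstable $n$ for \eqref{batchelor}.

\medskip
\textbf{Ideas of the proofs.} We follow the strategy that Hur and Lin \cite[Section 4]{HL}, building on Lin \cite{Lin}, used for shear flows with a free surface. One locates a neutral mode that can be a limit of growing modes. Near it one solves a scalar dispersion relation, which describes growing modes in only half of a neighborhood of the neutral wave speed. An imaginary term produced at the critical layer decides whether the root lies in that half. Here the part of the vortex away from the axis takes the place of the free surface, since it acts on the core through a boundary condition that depends on $c$.

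The neutral speed is $\Omega(0)$, an end point of the range of $\Omega$. That extreme values of a profile can be limits of unstable speeds was pointed out, for free surfaces, by Renardy and Renardy \cite{RR}. Our neutral mode becomes visible only after magnifying a neighborhood of the axis. This two-scale description of centre modes is due, at a formal level, to \cite{SB} and \cite{He}; for neutral long waves see \cite{LBP}. The exponent $\sqrt{n^2+8}$ is familiar from planar vorticity depletion \cite{BG,BCV}.

The imaginary term is smaller than several orders of real corrections. We isolate it exactly by using Floquet solutions in a complex annulus that surrounds both the axis and the critical layer. It matters that we work near $k=0$, where the outer problem does not depend on $q$.

The number $I_n$ turns out to be a contour integral, a kind of Taylor coefficient of fractional order. As in Darboux's method \cite{Ol}, its behavior for large $n$ is governed by the nearest complex solutions of $\Omega=\Omega(0)$, with $r^2$ as the variable. For Gaussian vorticity none of these is real, and so $I_n$ oscillates.

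Section 2 derives the growing-mode problem, and Section 3 proves the criterion. Section 4 treats the Batchelor vortex and Section 5 generic profiles. The appendix constructs the outer solution.

\section{Linearization about a vortex column}

\subsection{The steady flows}
From now on, profiles are functions of $s=r^2$. A prime denotes $d/ds$, and $D=s\,d/ds$. We consider the columns
\begin{equation}\label{column}
\bar{\mathbf v}=r\Omega(s)\,\mathbf e_\varphi+\delta U(s)\,\mathbf e_z,\qquad\delta\in\mathbb R,
\end{equation}
whose axial vorticity is $W=2(s\Omega)'$.

\begin{definition}\label{D:class}
A real function $u\in C^\infty([0,\infty))$ is \emph{admissible} if it is analytic near $s=0$ and $|u|_j:=\sup(1+s)^{2+j}|u^{(j)}(s)|<\infty$ for all $j\ge0$. The class $\mathcal W$ consists of the admissible $W$ with $W'\le0$ and $W'(0)<0$.
\end{definition}

We always assume that $W\in\mathcal W$ and that $U$ is admissible. Since
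\begin{equation}\label{Omega}
\Omega(s)=\frac1{2s}\int_0^sW\,d\sigma,\qquad \Omega'(s)=\frac1{2s^2}\int_0^s\sigma W'\,d\sigma,
\end{equation}
the function $\Omega$ is positive, strictly decreasing and $O(1/s)$, and $W(0)=2\Omega(0)$. We write
\[
\lambda=-\Omega'(0)=-W'(0)/4>0.
\]

\subsection{The growing-mode problem}
Let $n\ge2$, and set
\[
\beta=k/n,\qquad\tau=\beta\delta,\qquad\p=(\beta,\tau),\qquad Z=\Omega+\tau U,\qquad\zeta=Z-c,\qquad Q=1+\beta^2s.
\]
A normal mode with velocity $(u,v,w)$ and pressure $P$ satisfies
\begin{equation}\label{lin}
\begin{gathered}
in\zeta u-2\Omega v=-P_r,\qquad in\zeta v+Wu=-inP/r,\\
in\zeta w+2r\delta U'u=-ikP,\qquad (ru)_r+inv+ikrw=0.
\end{gathered}
\end{equation}
Put $u=inf/r$. The last three equations are equivalent to
\begin{equation}\label{fields}
v=-\frac{Wf+P}{r\zeta},\qquad w=-\frac{\beta P+2\delta U'f}{\zeta},\qquad P=\frac{2\zeta Df}{Q}-Gf,
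\end{equation}
where $G=(W+2\tau sU')/Q$. The first one reads $2\zeta DP=(n^2\zeta^2-2\Omega W)f-2\Omega P$. Inserting $P$ and using $QG=2\Omega+2sZ'$, we arrive at the equation of Howard and Gupta \cite{HG} in the form
\begin{equation}\label{HG}
4D\Big(\frac{Df}{Q}\Big)=Kf,\qquad K=n^2+\frac{2sG'}{\zeta}+\frac{sN}{\zeta^2},\qquad N=\frac{2\Omega(2\tau U'-\beta^2W)}{Q}.
\end{equation}

\begin{lemma}\label{L:mode}
Let $\im c>0$, and let $f\not\equiv0$ solve \eqref{HG} on $(0,\infty)$. Suppose that $s^{-n/2}f$ is analytic at $s=0$ and that
\begin{equation}\label{energy}
\int_1^\infty\Big(\frac{|Df|^2}{Q}+|f|^2\Big)\frac{ds}s<\infty.
\end{equation}
Then \eqref{fields} defines a smooth growing mode of finite energy per unit length.
\end{lemma}

\begin{proof}
Since $|\zeta|\ge\im c$, the fields are smooth for $r>0$ and solve \eqref{lin}. Near the axis we have $(Wf+P)/\zeta=nf+O(s^{n/2+1})$. Hence $r^{-n-1}(u+iv)$, $r^{-n+1}(u-iv)$, $r^{-n}w$ and $r^{-n}P$ are analytic in $s$, which means that the Cartesian components are smooth. For $s\ge1$,
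\[
s(|u|^2+|v|^2+|w|^2)\le C(Q|P|^2+|f|^2)\le C(|Df|^2/Q+|f|^2),
\]
so the energy is finite.
\end{proof}

\section{Linear instability of columns with axial flow}

When $\p=0$ and $c=\Omega(0)$, equation \eqref{HG} is the planar Rayleigh equation
\begin{equation}\label{planar}
4D^2f=(n^2+V)f,\qquad V(s)=\frac{2sW'(s)}{\Omega(s)-\Omega(0)}.
\end{equation}
The function $V$ is nonnegative, bounded and analytic near $0$, and $V(0)=8$. So $s=0$ is a regular singular point with exponents $\pm\mu/2$, where
\[
\mu=\sqrt{n^2+8}.
\]
For $n\ge2$ we have $n<\mu<n+2$ and $\mu\ne n+1$, so $\mu$ is not an integer. Let $F_\pm$ be the solutions for which $s^{\mp\mu/2}F_\pm$ is analytic at $0$ with value $1$. We write
\[
F_+=s^{\mu/2}g,\qquad h=g^{-2}=\sum_{j\ge0}h_js^j\quad\text{near }0.
\]

\begin{lemma}\label{L:planar}
Let $n_*=(n^2+1+\sup V)^{1/2}$. Then $F_+>0$ and $n\le2DF_+/F_+\le n_*$ on $(0,\infty)$. Up to a factor, the only solution of \eqref{planar} that satisfies \eqref{energy} with $Q=1$ is
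\[
F(s)=\mu F_+(s)\int_s^\infty\frac{d\sigma}{\sigma F_+(\sigma)^2}.
\]
It obeys $\mu/n_*\le FF_+\le\mu/n$. Moreover $F=F_-+T_nF_+$, where for all small $s>0$
\begin{equation}\label{Tn}
T_n=\mu\int_s^\infty\sigma^{-\mu-1}h\,d\sigma-\mu\sum_{j\ge0}\frac{h_js^{j-\mu}}{\mu-j}.
\end{equation}
\end{lemma}

\begin{proof}
The quotient $y=2DF_+/F_+$ satisfies $2Dy=n^2+V-y^2$ and $y(0)=\mu\in(n,n_*)$. By comparison it stays in $[n,n_*]$. This gives the bounds on $FF_+$, and shows that $F$ and $DF$ are $O(s^{-n/2})$ at infinity while $F_+$ grows. By reduction of order, $F$ is a solution.

The right side of \eqref{Tn} has derivative zero, so it is a constant. The solution $F-T_nF_+$ is then $s^{-\mu/2}$ times a power series with constant term $1$, and hence equals $F_-$.
\end{proof}

\begin{definition}
The \emph{index} of $W\in\mathcal W$ at the wave number $n\ge2$ is the real number $I_n=\mu T_n\sin\pi\mu$.
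\end{definition}

We shall need the constants
\begin{gather*}
\nu=\frac{n+\mu}2,\qquad \Lambda_0=4\nu(\nu+1)\lambda^2,\qquad b_n=\int_0^\infty\frac{x^n\,dx}{(1+x)^{2\nu+2}},
\end{gather*}
and the small quantity
\begin{equation}\label{eps}
\eps=N(0)=4\Omega(0)\,\beta\,\big(\delta U'(0)-\beta\,\Omega(0)\big).
\end{equation}

\begin{theorem}[Linear instability of columns with a negative index]\label{T:criterion}
Let $W\in\mathcal W$, let $U$ be admissible, and suppose that $I_n<0$ for some $n\ge2$. There is $\eta>0$ such that the column \eqref{column} has a growing mode with wave numbers $n$ and $k=n\beta$ whenever
\[
|\beta|+|\beta\delta|<\eta\qquad\text{and}\qquad\eps>0.
\]
Its speed satisfies $c=Z(0)+O(\eps)$ and, as $\p\to0$,
\begin{equation}\label{rate}
\im c=\Big(\frac{\lambda|I_n|}{\nu(\nu+1)b_n}+o(1)\Big)\Big(\frac{\eps}{\Lambda_0}\Big)^{\mu_\p+1},\qquad\mu_\p=\mu+O(|\p|).
\end{equation}
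In particular, if $\delta U'(0)\ne0$, the column is unstable for all small $k$ of the sign of $\delta U'(0)$, with a growth rate comparable to $|k|^{\mu+1}$.
\end{theorem}

\subsection{The neutral limiting mode}
We label the wave speed by its critical point, writing $c=Z(a)$ with $a$ small and complex. Then $\zeta=(s-a)E(s,a)$, where $E$ is the divided difference of $Z$. We also write $N=\eps+sN_1$, where $N_1$ vanishes when $\p=0$.

Fix $\rho>0$ so small that, for $|s|\le2\rho$ and all small complex $a$ and $\p$, the functions $Q,G,N_1,E$ are holomorphic and $Q,E$ have no zeros. In this disc \eqref{HG} becomes
\begin{equation}\label{outer}
4D\Big(\frac{Df}Q\Big)=\Big(n^2+\frac{2G'}{E}\frac{s}{s-a}+\frac{N_1}{E^2}\frac{s^2}{(s-a)^2}+\frac{\eps}{E^2}\frac{s}{(s-a)^2}\Big)f.
\end{equation}
Its only singular points there are $0$ and $a$. For the moment we regard $a$, $\eps$ and $\p$ as independent complex parameters.

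The substitution
\[
s=-ax,\qquad\eps=a\Lambda
\]
leaves $D$ unchanged and turns \eqref{outer} into
\begin{equation}\label{inner}
4D\Big(\frac{Df}Q\Big)=\Big(n^2+\frac{2G'}{E}\frac{x}{1+x}+\frac{N_1}{E^2}\frac{x^2}{(1+x)^2}-\frac{\Lambda}{E^2}\frac{x}{(1+x)^2}\Big)f,
\end{equation}
with $Q,G',N_1,E$ evaluated at $s=-ax$. The coefficients of \eqref{inner} are holomorphic in $(a,\Lambda,\p)$, also at $a=0$. They are real when $x$ and the parameters are real. At $a=0$, $\p=0$ we obtain
\begin{equation}\label{model}
4D^2f=\Big(n^2+\frac{8x}{1+x}-\frac{\Lambda}{\lambda^2}\frac{x}{(1+x)^2}\Big)f.
\end{equation}
For every $\Lambda$, the point $x=\infty$ is a regular singular point of \eqref{model} with exponents $\pm\mu/2$.

\begin{lemma}\label{L:neutral}
For $\Lambda=\Lambda_0$, equation \eqref{model} has the solution
\[
f_*(x)=x^{n/2}(1+x)^{-\nu}=x^{-\mu/2}(1+1/x)^{-\nu}.
\]
\end{lemma}

\begin{proof}
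With $y=x/(1+x)$ we have $Df_*=(n/2-\nu y)f_*$ and $Dy=y(1-y)$. Therefore
\[
4D^2f_*/f_*=n^2+4\nu(\nu-n)y-4\nu(\nu+1)y(1-y),
\]
and $4\nu(\nu-n)=\mu^2-n^2=8$.
\end{proof}

The function $f_*$ is regular at the axis and decays at infinity. It is our neutral limiting mode. If $\eps>0$, then $a\approx\eps/\Lambda_0$ is positive, and the singularity of $f_*$ at $x=-1$ is a critical layer inside the fluid.

\subsection{Reduction to a scalar equation}
The mean of a holomorphic function over the circles of an annulus centered at $0$ does not depend on the radius. We call it simply the mean. All powers are principal values.

\begin{lemma}\label{L:floquet}
There is a holomorphic function $\hat\mu(a,\eps,\p)$ near the origin, with $\hat\mu(0)=\mu$, such that the following hold.

{\rm(a)} In $|a|<|s|<2\rho$, equation \eqref{outer} has independent solutions $f_\pm=s^{\pm\hat\mu/2}\phi_\pm(s)$, with $\phi_\pm$ single-valued and of mean $1$. They are holomorphic in the parameters and reduce to $F_\pm$ at the origin.

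{\rm(b)} For $(a,\Lambda,\p)$ near $(0,\Lambda_0,0)$, equation \eqref{inner} has independent solutions $\hat f_\pm=x^{\pm\hat\mu/2}\hat\phi_\pm(x)$ in $1<|x|<2\rho/|a|$, where $\hat\mu=\hat\mu(a,a\Lambda,\p)$. They are holomorphic in the parameters, and $\hat\phi_\pm(x)=\phi_\pm(-ax)$ if $a\ne0$.

{\rm(c)} For real parameters, $\hat\mu$ is real and $\hat f_\pm(x)$ is real for $x>1$.
\end{lemma}

\begin{proof}
Equation \eqref{outer} is a trace-free system for $(f,Df/Q)$. Its monodromy matrix along $|s|=\rho$ has determinant $1$ and is holomorphic in the parameters. At the origin its eigenvalues are $e^{\pm i\pi\mu}$, which are distinct because $\mu\notin\mathbb Z$. So nearby they are $e^{\pm i\pi\hat\mu}$ with $\hat\mu$ holomorphic, and the eigenvectors may be chosen holomorphic too.

The corresponding solutions have the form $s^{\pm\hat\mu/2}\phi_\pm$ with $\phi_\pm$ single-valued. At the origin they are multiples of $F_\pm$, so the means of $\phi_\pm$ do not vanish and can be normalized to $1$. This determines $f_\pm$ uniquely and proves (a).

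The same argument applies to \eqref{inner} on $|x|=2$. At $(0,\Lambda_0,0)$ the two solutions are the Frobenius solutions $x^{\pm\mu/2}(1+O(1/x))$ of \eqref{model} at infinity, so the means can again be normalized to $1$. If $a\ne0$, the circles $|s|=2|a|$ and $|s|=\rho$ are homotopic in the annulus. The exponents therefore agree, and by continuity they agree at $a=0$ as well. A dilation preserves the mean, so uniqueness gives $\hat\phi_\pm(x)=\phi_\pm(-ax)$. This proves (b).

For real parameters, the map $f(x)\mapsto\overline{f(\bar x)}$ takes normalized solutions to normalized solutions, with $\hat\mu$ replaced by its conjugate. The same is true in the variable $s$. Uniqueness gives (c).
\end{proof}

Let $f_0=x^{n/2}(1+O(x))$ be the Frobenius solution of \eqref{inner} at $x=0$. It continues to the disc $|x|<2\rho/|a|$ cut along the negative axis, since the cut contains both singular points. We define $A$ and $B$ by
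\begin{equation}\label{AB}
f_0=A\hat f_-+B\hat f_+\qquad\text{for }|x|>1,\quad|\arg x|<\pi.
\end{equation}

\begin{lemma}\label{L:AB}
The functions $A$ and $B$ are holomorphic in $(a,\Lambda,\p)$ near $(0,\Lambda_0,0)$, and they are real for real arguments. At $(0,\Lambda_0,0)$,
\[
A=1,\qquad B=0,\qquad\partial_\Lambda B=-\frac{b_n}{4\mu\lambda^2}.
\]
\end{lemma}

\begin{proof}
The exponents at $x=0$ are $\pm n/2$ for all parameters, and $f_0$ belongs to the larger one. Its Cauchy data at $x=2$ are thus holomorphic in the parameters, and real when these are real. Lemma \ref{L:floquet} gives the first assertion, and Lemma \ref{L:neutral} gives the values of $A$ and $B$.

Let $\dot f=\partial_\Lambda f_0$ at $(0,\Lambda_0,0)$. By \eqref{model},
\[
4D(f_*D\dot f-\dot fDf_*)=-\frac{x f_*^2}{\lambda^2(1+x)^2}.
\]
For $a=0$ and $\p=0$, the functions $\hat\phi_\pm$ are holomorphic at $x=\infty$ and $\hat\mu=\mu$, for every $\Lambda$. Hence $\dot f=(\partial_\Lambda B)\hat f_++O(x^{-\mu/2})$ at infinity, and this may be differentiated. So $f_*D\dot f-\dot fDf_*$ tends to $\mu\,\partial_\Lambda B$ at infinity, and it vanishes at $0$. Integration against $dx/x$ completes the proof.
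\end{proof}

The region $s\ge\rho$ enters only through the next lemma, which is proved in the appendix. From here on $\p$ is real and $\eps$ is given by \eqref{eps}.

\begin{lemma}\label{L:outer}
For small real $\p$ and small complex $a$, there is a number $T(a,\p)$ such that $f_-+Tf_+$ continues from $s=\rho$ to a solution of \eqref{HG} on $[\rho,\infty)$, with $c=Z(a)$, which satisfies \eqref{energy}. The function $T$ is holomorphic in $a$, and $T(a,\p)\to T_n$ as $(a,\p)\to0$.
\end{lemma}

\subsection{Proof of Theorem \ref{T:criterion}}
Let $\p$ be small and $\eps>0$. For $\Lambda$ in a small fixed disc about $\Lambda_0$, put $a=\eps/\Lambda$, so that $\re a>0$. Define the holomorphic functions
\[
\Phi_0(\Lambda)=B(a,\Lambda,\p),\qquad\Phi(\Lambda)=\Phi_0(\Lambda)-e^{i\pi\hat\mu}a^{\hat\mu}\,T(a,\p)\,A(a,\Lambda,\p),
\]
where $\hat\mu=\hat\mu(a,\eps,\p)$.

\emph{Step 1. A zero of $\Phi$ with $\im a<0$ gives a growing mode.} Since $Z$ is real on the real axis,
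\begin{equation}\label{imc}
\im c=\im Z(a)=(-\lambda+o(1))\im a,
\end{equation}
and so $\im c>0$. We also have $e^{i\pi\hat\mu}a^{\hat\mu}=(-a)^{\hat\mu}$. The physical ray $s>0$ corresponds to $\arg x=-\arg(-a)\in(-\pi,0)$, which avoids the cut. On this ray, Lemma \ref{L:floquet}(b) gives $\hat f_\pm=(-a)^{\mp\hat\mu/2}f_\pm$. If $\Phi=0$, then \eqref{AB} becomes
\[
f_0=(-a)^{\hat\mu/2}A\,(f_-+Tf_+).
\]
By Lemma \ref{L:outer}, the solution that is regular at the axis therefore satisfies \eqref{energy}, and Lemma \ref{L:mode} applies.

\emph{Step 2. The function $\Phi$ has a zero.} As $\p\to0$ we have $\eps\to0$. Both $\Phi$ and $\Phi_0$ then converge uniformly on the disc to $B(0,\Lambda,0)$, which has a simple zero at $\Lambda_0$ by Lemma \ref{L:AB}. By Hurwitz's theorem, $\Phi$ has a zero $\Lambda_\p$ for all small $\p$, and $\Lambda_\p\to\Lambda_0$.

\emph{Step 3. The sign of the imaginary part.} The function $\Phi_0$ is real on the real axis, and its derivative converges locally uniformly. Hence
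\[
\im\Phi_0(\Lambda_\p)=\Big(-\frac{b_n}{4\mu\lambda^2}+o(1)\Big)\im\Lambda_\p.
\]
Let $\mu_\p=\hat\mu(0,0,\p)$, which is real, and let $a_0=\eps/\Lambda_0$. At $\Lambda=\Lambda_\p$ we have $a/a_0\to1$ and $\hat\mu-\mu_\p=O(\eps)$, so $a^{\hat\mu}=a_0^{\mu_\p}(1+o(1))$. Consequently
\[
\im\big(e^{i\pi\hat\mu}a^{\hat\mu}TA\big)=a_0^{\mu_\p}\big(T_n\sin\pi\mu+o(1)\big).
\]
These two imaginary parts are equal, because $\Phi(\Lambda_\p)=0$. It follows that $\im\Lambda_\p=-4\lambda^2b_n^{-1}a_0^{\mu_\p}(I_n+o(1))$, and so
\[
\im a=-\frac{\eps\im\Lambda_\p}{|\Lambda_\p|^2}=\frac{I_n+o(1)}{\nu(\nu+1)b_n}\,a_0^{\mu_\p+1}.
\]
Since $I_n<0$, this is negative for small $\p$. Step 1 gives the growing mode, and \eqref{imc} gives \eqref{rate}.

Finally, fix $\delta$ with $\delta U'(0)\ne0$. For small $\beta$ of the sign of $\delta U'(0)$, the number $\eps$ is positive and comparable to $|\beta|$, and $\eps^{\mu_\p-\mu}\to1$. This proves the last assertion. \qed

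\section{Instability of the Batchelor vortex}

\subsection{The main theorem and examples}

\begin{theorem}[Linear instability at every swirl number]\label{T:batchelor}
The Lamb--Oseen profile $W=2e^{-s}$ has $I_n<0$ for all $n$ in a set $\mathcal N$ of positive lower density. For each $n\in\mathcal N$ there is $\eta_n>0$ such that, for every $q>0$, the Batchelor vortex \eqref{batchelor} has a growing mode with wave numbers $n$ and $k$ whenever
\begin{equation}\label{band}
0<-\frac kn<\min\Big\{\frac1q,\ \frac{q\,\eta_n}{1+q}\Big\}.
\end{equation}
\end{theorem}

\begin{corollary}[Nonlinear instability]\label{C:nonlinear}
Let $\bar{\mathbf v}$ be the Batchelor vortex with any $q>0$, or any column as in Theorem \ref{T:criterion} with $\delta U'(0)\ne0$. For every sufficiently large $L$ and every integer $m\ge2$ there is $d_0>0$ with the following property. There are strong solutions $\mathbf v$ of \eqref{euler}, $L$-periodic in $z$, whose initial vorticity is arbitrarily close to that of $\bar{\mathbf v}$ in $L^{3/2}\cap H^m$, and for which $\|\mathbf v(t)-\bar{\mathbf v}\|_{L^\infty}\ge d_0$ at some time $t$.
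\end{corollary}

\begin{proof}
After a rescaling of the period, this is the conclusion of \cite[Theorem 1.2]{AO}. That theorem has three hypotheses.
\begin{enumerate}
\item The column and all its derivatives are bounded.
\item Its vorticity satisfies $|\bar\omega|+r|\nabla\bar\omega|\le Cr^{-b}$ for some $b>0$.
\item The linearized vorticity equation has a growing mode $\omega$ such that $\omega$ and $\bar{\mathbf v}\cdot\nabla\omega$ lie in $L^{3/2}$ over one period. (Any exponent in $(1,2)$ is allowed.)
\end{enumerate}
The first two follow from Definition \ref{D:class}.

For the third, take the mode with $|k|=2\pi/L$ and call its velocity $\mathbf u$. The linearized vorticity equation says that $in\zeta\omega$, plus a bounded strictly triangular matrix applied to $\omega$, equals $\bar\omega\cdot\nabla\mathbf u-\mathbf u\cdot\nabla\bar\omega$. Since $\bar\omega$ has no radial component, this expression involves no radial derivative of $\mathbf u$. Hence $|\omega|+|\bar{\mathbf v}\cdot\nabla\omega|\le C(1+r)^{-4}|\mathbf u|$. As $\mathbf u\in L^2$, H\"older's inequality finishes the proof.
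\end{proof}

\begin{remark}[The upper neutral wave number]
If $(1+q)/q^2<\eta_n$, then \eqref{band} is the whole interval $0<-k/n<1/q$. By \eqref{eps} and \eqref{rate}, the modes become neutral at both of its ends. For large $q$ this gives limiting modes at $-k/n=1/q$, whose existence is raised as a problem in \cite{AO}. They concentrate at the axis. We say nothing about the ring-shaped limiting modes expected for $q<\sqrt2$ \cite{SC}, which are the ones discussed there.
\end{remark}

\begin{remark}[An explicit example]\label{R:KS}
The Kaufmann--Scully vortex has $\Omega=1/(1+s)$, $W=2/(1+s)^2$ and $V=8/(1+s)^2$. Equation \eqref{planar} is then hypergeometric. With $d=(\mu-n)/2\in(0,1)$, the solution $F$ is a multiple of
\[
s^{-n/2}(1+1/s)^2\,{}_2F_1(\nu+2,\,2-d;\,n+1;\,-1/s).
\]
The connection formula for ${}_2F_1$ at infinity \cite[Chapter 5]{Ol}, together with the identity $\Gamma(-\mu)\sin\pi\mu=-\pi/\Gamma(\mu+1)$, gives
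\[
I_n=-\frac{\pi\,\Gamma(\nu+2)\,\Gamma(\nu-1)}{\Gamma(\mu)^2\,\Gamma(2-d)\,\Gamma(-1-d)}.
\]
Since $\Gamma>0$ on $(-2,-1)$, we have $I_n<0$ for every $n\ge2$. So every admissible axial flow with $U'(0)\ne0$ destabilizes this vortex, already at $n=2$.
\end{remark}

\subsection{Reduction to a contour integral}
Let $Y=(V-8)/4$, so that $Y(0)=0$. The function $g=s^{-\mu/2}F_+$ satisfies $D^2g+\mu Dg=Yg$. Integrating along the segment from $0$ to $s$, we get
\begin{equation}\label{volterra}
Dg(s)=\int_0^s\Big(\frac\sigma s\Big)^\mu Yg\,\frac{d\sigma}\sigma,\qquad g(s)=1+\frac1\mu\int_0^s\Big(1-\Big(\frac\sigma s\Big)^\mu\Big)Yg\,\frac{d\sigma}\sigma.
\end{equation}
This holds for $s>0$, and also for complex $s$ in any star-shaped domain to which $V$ extends holomorphically. By Gronwall's inequality,
\begin{equation}\label{gbound}
|g(s)-1|\le\exp\Big(\frac1\mu\int_0^s|Y|\,\frac{|d\sigma|}{|\sigma|}\Big)-1,\qquad|Dg(s)|\le\frac1\mu\max_{[0,s]}|Yg|.
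\end{equation}

\begin{lemma}\label{L:hankel}
Let $\mathcal D$ be a closed star-shaped neighborhood of $0$, bounded by a piecewise smooth Jordan curve that meets the positive axis only at $R_1$. Suppose that $V|_{[0,R_1]}$ extends holomorphically to a neighborhood of $\mathcal D$, and that $g\ne0$ on $\mathcal D$. Write
\[
\langle u\rangle=\int_{\partial\mathcal D}(-s)^{-\mu}u(s)\,\frac{ds}s,
\]
where the path runs counterclockwise from $R_1+i0$ to $R_1-i0$. Then
\[
\Big|I_n+\frac{\mu^2}{2i}\langle h\rangle\Big|\le\frac{\mu^2}{n}\,R_1^{-\mu}h(R_1).
\]
\end{lemma}

\begin{proof}
On a small circle $|s|=t$, the integral of $(-s)^{-\mu}s^{j-1}$ is $2i\sin(\pi\mu)\,t^{j-\mu}/(\mu-j)$. Deform $\partial\mathcal D$ onto this circle and the two sides of $[t,R_1]$. This gives
\[
\langle h\rangle=2i\sin\pi\mu\,\Big(\sum_{j\ge0}\frac{h_jt^{j-\mu}}{\mu-j}-\int_t^{R_1}s^{-\mu-1}h\,ds\Big).
\]
By \eqref{Tn}, therefore,
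\[
I_n+\frac{\mu^2}{2i}\langle h\rangle=\mu^2\sin\pi\mu\int_{R_1}^\infty\frac{ds}{sF_+^2}.
\]
By Lemma \ref{L:planar}, the last integral is at most $F_+(R_1)^{-2}/n$.
\end{proof}

\begin{proposition}\label{P:darboux}
Let $W\in\mathcal W$. Suppose that $V|_{[0,R_0)}$ extends meromorphically to $|s|<R_0$ and has a pole there. Suppose also that the poles $s_1,\dots,s_J$ of least modulus $R$ are simple and not real, and let $v_1,\dots,v_J$ be their residues. Then, as $n\to\infty$,
\begin{equation}\label{darboux}
I_n=\frac\pi4\sum_{j=1}^Jv_j(-s_j)^{-\mu-1}+O\Big(R^{-\mu}\,\frac{\log\mu}\mu\Big).
\end{equation}
Each of the inequalities $I_n<0$ and $I_n>0$ holds on a set of $n$ of positive lower density.
\end{proposition}

\begin{proof}
Fix $R_1\in(R,R_0)$ so that the disc $|s|\le R_1$ contains no further pole. For large $n$, let $\mathcal D$ be this disc with the sets
\[
\{|s|>R(1-1/\mu),\ |\arg(s/s_j)|<1/\mu\},\qquad j=1,\dots,J,
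\]
removed. Constants below do not depend on $n$.

The set $\mathcal D$ is star-shaped, and its distance from the poles is at least $1/(C\mu)$. Hence $|Y|\le C\mu$ on $\mathcal D$, and the integral in \eqref{gbound} is at most $C\log\mu$. With $y=Dg/g$, we conclude that
\begin{equation}\label{hy}
h=1+O(\mu^{-1}\log\mu),\qquad y=O(1)\qquad\text{on }\mathcal D.
\end{equation}
The inner arcs of $\partial\mathcal D$ have length $O(1/\mu)$, its radial sides start at $|s|=R(1-1/\mu)$, and the rest lies on $|s|=R_1$. Therefore
\begin{equation}\label{length}
\int_{\partial\mathcal D}|s|^{-\mu-1}\,|ds|\le C\mu^{-1}R^{-\mu}.
\end{equation}

Integration by parts gives $\langle Du\rangle=\mu\langle u\rangle+O(R_1^{-\mu}|u(R_1)|)$. We apply this to $h$ and to $yh$. Since $Dy=Y-\mu y-y^2$, we have
\[
Dh=-2yh,\qquad D(yh)=(Y-\mu y-3y^2)h.
\]
It follows that
\[
\mu\langle h\rangle=-2\langle yh\rangle+O(R_1^{-\mu}),\qquad2\mu\langle yh\rangle=\langle(Y-3y^2)h\rangle+O(R_1^{-\mu}).
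\]
By \eqref{hy}, $(Y-3y^2)h=Y+O(\log\mu)$ on $\partial\mathcal D$. Combining this with \eqref{length} and Lemma \ref{L:hankel}, we obtain
\[
I_n=\frac1{2i}\langle Y\rangle+O(R^{-\mu}\mu^{-1}\log\mu).
\]
Now move the path in $\langle Y\rangle$ out to the full circle $|s|=R_1$. The circle contributes $O(R_1^{-\mu})$, and the poles contribute $-2\pi i\sum_j(v_j/4)(-s_j)^{-\mu}/s_j$. This proves \eqref{darboux}.

Write $-s_j=Re^{i\theta_j}$. The $\theta_j$ are distinct points of $(-\pi,\pi)\setminus\{0\}$. Since $\mu-n\to0$,
\[
\frac4\pi R^{\mu+1}I_n=t_n+o(1),\qquad t_n=\sum_{j=1}^Jv_je^{-i(n+1)\theta_j}.
\]
The sequence $t_n$ is bounded, and it is real because the poles come in conjugate pairs. Its Ces\`aro mean is $0$, and that of $t_n^2$ is $\sum|v_j|^2>0$. So the positive and negative parts of $t_n$ each have lower mean at least $2\gamma$, where $\gamma=\sum|v_j|^2/(4\sup|t_n|)$. Each of the inequalities $t_n<-\gamma$ and $t_n>\gamma$ therefore holds on a set of positive lower density.
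\end{proof}

\subsection{Proof of Theorem \ref{T:batchelor}}
For $W=2e^{-s}$ we have $\Omega=(1-e^{-s})/s$ and
\[
V(s)=\frac{4s^2}{M(s)},\qquad M(s)=(s-1)e^s+1,\qquad M'(s)=se^s.
\]
The function $M$ has a double zero at $0$ and is positive elsewhere on the real line. Its other zeros are simple, because $M'\ne0$ there.

Such zeros exist. Otherwise $M(s)/s^2$ would be a zero-free entire function of order one, hence of the form $e^{\alpha_0+\alpha_1s}$ by Hadamard's theorem. This is impossible, since $M(s)\to1$ as $s\to-\infty$. Thus $V$ is meromorphic in the plane, it has poles, and all of them are simple and not real. Proposition \ref{P:darboux} provides the set $\mathcal N$.

The flow \eqref{batchelor} is $q$ times the column \eqref{column} with this $\Omega$, with $U=e^{-s}$ and with $\delta=1/q$. The factor $q$ only rescales time. Here $\eps=-4\beta(\beta+1/q)$, which is positive exactly when $0<-\beta<1/q$. Also $|\beta|+|\beta\delta|=|\beta|(1+q)/q$. For $n\in\mathcal N$ we take $\eta_n$ to be the number $\eta$ of Theorem \ref{T:criterion}, which does not depend on $\delta$. \qed

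\section{Instability of general vortex columns}

The hypothesis of Proposition \ref{P:darboux} is special, but a negative index is typical. We give $\mathcal W$ the topology of the seminorms $|\cdot|_j$ of Definition \ref{D:class}.

\begin{theorem}[Generic instability]\label{T:generic}
The profiles that have $I_n<0$ for some $n\ge2$ form an open and dense subset of $\mathcal W$. For each of them, the column \eqref{column} is linearly and nonlinearly unstable for every admissible $U$ with $U'(0)\ne0$ and every $\delta\ne0$.
\end{theorem}

\begin{proof}
The second assertion follows from Theorem \ref{T:criterion} and Corollary \ref{C:nonlinear}.

\emph{Openness.} We show that $T_n$ is continuous on $\mathcal W$. Let $m$ be the least integer above $\mu$. Letting $s\to0$ in \eqref{Tn}, we find
\[
\frac{T_n}\mu=\int_1^\infty\frac{ds}{sF_+^2}+\int_0^1s^{-\mu-1}\Big(h-\sum_{j<m}h_js^j\Big)ds-\sum_{j<m}\frac{h_j}{\mu-j}.
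\]
For each $S>0$, the function $Y_1=Y/s\in C^m([0,S])$ depends continuously on $W$. By \eqref{volterra}, $g=1+\mathcal Kg$, where
\[
(\mathcal Kg)(0)=0,\qquad(\mathcal Kg)'(s)=\int_0^1t^\mu\,Y_1(ts)\,g(ts)\,dt.
\]
The operator $\mathcal K$ is compact on $C^m([0,S])$ and depends continuously on $Y_1$. By Gronwall's inequality, $1-\mathcal K$ is injective, and so it is invertible. Hence $g\in C^m([0,S])$ depends continuously on $W$, and so do the last two terms in the formula for $T_n$. The first term is continuous by dominated convergence, since $F_+(s)\ge F_+(1)s^{n/2}$ for $s\ge1$.

\emph{Density.} Let $W\in\mathcal W$. Choose $R_1>0$ so that $V|_{[0,R_1]}$ extends holomorphically to a neighborhood of $|s|\le R_1$. By \eqref{gbound} and Lemma \ref{L:hankel},
\begin{equation}\label{small}
I_n=O(\mu^2R_1^{-\mu}).
\end{equation}
Let $s_0=R_1/3$. Take a smooth nonincreasing function $\chi$ that is constant on $[0,s_0]$ and zero on $[2s_0,\infty)$, and such that $-\chi'$ is positive and increasing on some interval $(s_0,s_0+\ell)$. Fix $t>0$ and put $\tilde W=W+t\chi\in\mathcal W$. A tilde will mark the quantities that belong to $\tilde W$. Since $t$ may be arbitrarily small, it suffices to find $n$ with $\tilde I_n<0$.

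Let $\Delta=\Omega(0)-\Omega$. By \eqref{Omega}, $\tilde\Delta=\Delta+t\Delta_1$, where $\Delta_1=0$ on $[0,s_0]$ and $0\le\Delta_1\le C(s-s_0)^2|\chi'(s)|$ on $(s_0,s_0+\ell)$. Since
\[
\tilde V-V=\frac{2ts\,(|\chi'|\Delta-|W'|\Delta_1)}{\Delta\tilde\Delta},
\]
the bounded function $\tilde V-V$ vanishes on $[0,s_0]$ and is positive on an interval $(s_0,s_2)$ with $s_2<R_1$.

In particular $\tilde F_\pm=F_\pm$ on $(0,s_0]$. The Wronskian $FD\tilde F-\tilde FDF$ equals $\mu(\tilde T_n-T_n)$ there, and it tends to $0$ at infinity. So \eqref{planar} gives
\[
\tilde I_n-I_n=-\frac{\sin\pi\mu}4\int_{s_0}^\infty(\tilde V-V)\,F\tilde F\,\frac{ds}s.
\]
By Lemma \ref{L:planar} and \eqref{gbound}, as $n\to\infty$ we have $F\tilde F=s^{-\mu}(1+o(1))$ uniformly on $[s_0,s_2]$, and $F\tilde F\le Cs_2^{-\mu}(s_2/s)^n$ for $s\ge s_2$. With $s_1=(s_0+s_2)/2$, the integral is therefore at least $C^{-1}s_1^{-\mu}-Cs_2^{-\mu}$.

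For large even $n$ we have $\sin\pi\mu=\sin\pi(\mu-n)\ge1/n$, because $\mu-n\sim4/n$. Since $s_1<s_2<R_1$, it follows from \eqref{small} that $\tilde I_n<0$ for all large even $n$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{L:outer}}

On $[\rho,\infty)$ the function $\Omega(0)-\Omega$ is bounded below by a positive constant. The decay of $W$ and $U$ shows that $sG'-sW'$ and $sN$ are $O(|\p|)$ uniformly there. Hence the potential $K$ in \eqref{HG}, with $c=Z(a)$, converges uniformly on $[\rho,\infty)$ to $n^2+V$ as $(a,\p)\to0$. Since $V\ge0$, we have $|K|\le C$ and $\re K\ge1$ for small parameters. Also $K$ is holomorphic in $a$ with values in $L^\infty$.

Let $X_\beta$ be the Hilbert space of functions on $[\rho,\infty)$ with norm
\[
\|f\|_\beta^2=\int_\rho^\infty\Big(\frac{|Df|^2}Q+|f|^2\Big)\frac{ds}s.
\]
Functions of bounded support are dense in it, as one sees by multiplying with dilates of a cutoff. The form
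\[
\mathfrak a(f,\psi)=\int_\rho^\infty\Big(\frac{4\,Df\,D\bar\psi}Q+Kf\bar\psi\Big)\frac{ds}s
\]
is bounded and coercive on $X_\beta$, with constants independent of $a$ and $\p$.

Fix a smooth real function $\psi_0$ of bounded support with $\psi_0(\rho)=1$. We apply the Lax--Milgram theorem to $f-\psi_0$, in the subspace of functions that vanish at $\rho$. It shows that \eqref{HG} has exactly one solution $f\in X_\beta$ with $f(\rho)=1$. This solution is holomorphic in $a$, and $\|f\|_\beta\le C$. Integration by parts gives
\[
4Df(\rho)/Q(\rho)=-\mathfrak a(f,\psi_0),
\]
so $Df(\rho)$ is bounded and holomorphic in $a$.

Now let $(a,\p)\to0$ along a sequence. The Cauchy data at $\rho$ are bounded, so a subsequence of the solutions converges in $C^1_{\rm loc}$ to a solution of \eqref{planar}. By Fatou's lemma the limit lies in $X_0$. By Lemma \ref{L:planar} it equals $F/F(\rho)$. As the limit does not depend on the subsequence, $Df(\rho)\to DF(\rho)/F(\rho)$.

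Finally, write $f=\alpha_-f_-+\alpha_+f_+$ near $s=\rho$. By Lemma \ref{L:floquet}(a), the coefficients $\alpha_\pm$ are holomorphic in $a$, and $(\alpha_-,\alpha_+)\to(1,T_n)/F(\rho)$. Thus $T=\alpha_+/\alpha_-$ has the required properties. \qed

\end{document}
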